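\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\C}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}

\title{The stable marriage of Poisson and Lebesgue percolates\\
below appetite one in every dimension $d\ge2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the stable allocation of $\R^d$ to a Poisson process of unit
intensity in which each center claims volume $\alpha$. Let $\alpha_p(d)$ be
the percolation threshold of the claimed set. Freire, Popov and Vachkovskaia
proved that $\alpha_p(d)>0$ and $\limsup_{d}2^d\alpha_p(d)\le1$, and asked
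whether $\alpha_p(d)<1$ in low dimensions, in particular in the plane. We
prove that $\alpha_p(d)<1$ for every $d\ge2$, and that $2^d\alpha_p(d)\to1$.
Our main estimate also shows that at $\alpha=1$ the distance from a site to
its center has tail $O(s^{-d/2})$. This improves the bound of Holroyd,
Pemantle, Peres and Schramm for every $d\ge 2$, and the exponent is optimal
in the plane.
\end{abstract}

\section{Introduction}

Let $\Xi$ be a Poisson process of unit intensity in $\R^d$, $d\ge2$. Its
points are called \emph{centers}, and points of $\R^d$ are called
\emph{sites}. An \emph{allocation} with \emph{appetite} $\alpha$ is a
measurable map $\psi:\R^d\to\Xi\cup\{\infty,\Delta\}$ such that
$\psi^{-1}(\Delta)$ is null and each \emph{territory} $\psi^{-1}(\xi)$ has
volume at most $\alpha$. A center is \emph{sated} if its territory has volume
$\alpha$. A site $x$ is \emph{unclaimed} if $\psi(x)=\infty$. If
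$\psi(x)\notin\{\xi,\Delta\}$, we say that
\begin{itemize}
\item $x$ \emph{desires} $\xi$ if $x$ is unclaimed or
$\|x-\xi\|<\|x-\psi(x)\|$;
\item $\xi$ \emph{covets} $x$ if $\xi$ is unsated or $\|x-\xi\|<\|x'-\xi\|$
for some $x'\in\psi^{-1}(\xi)$.
\end{itemize}
The allocation is \emph{stable} if no pair $(x,\xi)$ has both properties.

Hoffman, Holroyd and Peres \cite{HHP1} proved that almost surely a stable
allocation exists and is unique up to null sets. They also proved that almost
surely all centers are sated if $\alpha\le1$, almost all sites are claimed if
$\alpha\ge1$, and the unclaimed sites have infinite volume if $\alpha<1$. Let
$\C$ be the closure of $\psi^{-1}(\Xi)$, and put
\[
\alpha_p(d)=\sup\{\alpha:\ \PP(0\text{ lies in an unbounded component of }\C)=0\}.
\]
Trivially $\alpha_p(d)\le1$.

\subsection*{Previous results}

The percolation question was raised in \cite{HHP1}. Freire, Popov and
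Vachkovskaia \cite{FPV} proved that $\alpha_p(d)>0$ for all $d\ge2$, and that
the unclaimed set percolates for small $\alpha$. They also noted that $\C$
contains the Boolean model of balls of volume $\alpha$, and deduced from a
theorem of Penrose \cite{Pen} that
\begin{equation}\label{eq:FPV}
\limsup_{d\to\infty}2^d\alpha_p(d)\le1 .
\end{equation}
Thus $\alpha_p(d)<1$ for large $d$. They left this inequality open for $d=2$
and other small $d$; their simulations suggest $\alpha_p(2)\approx0.7$. The
Boolean comparison does not help in the plane, where the numerical value of
the Boolean threshold is about $1.128$ \cite{QTZ}.

Later work concerns small appetites. Gou\'er\'e \cite{Gou} proved that for
small $\alpha$ the diameter of the component of the origin has all moments,
and D\'iaz Pach\'on \cite{DP} extended the subcritical phase to random
appetites. To our knowledge, the inequality $\alpha_p(d)<1$ in low dimensions
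and the sharpness of \eqref{eq:FPV} have both remained open. (Percolation
below the critical density was recently proved for a different
mass-redistribution model, the divisible sandpile, by Bou-Rabee and
Panagiotis \cite{BP}.)

For $\alpha=1$ let $X=\|\psi(0)\|$. By \cite{HHP1}, $\E X=\infty$ if $d=2$,
and $\E X^d=\infty$ if $d\ge3$. The best upper bound we know of is due to
Holroyd, Pemantle, Peres and Schramm \cite{HPPS}. It is
$\PP(X>s)\le Cs^{-a(d)}$, where $a(2)=0.496\ldots$, $a(3)=0.449\ldots$, and
$a(d)<1$ for all $d$.

\subsection*{New results}

\begin{theorem}\label{thm:main}
For every $d\ge2$ we have $\alpha_p(d)<1$. More precisely, there are
$\alpha_0<1$ and $h<\infty$, depending only on $d$, such that the following
hold for all $\alpha\in[\alpha_0,1]$.
\begin{enumerate}
\item[(i)] Almost surely $\C\cap(\R^2\times[-h,h]^{d-2})$ has an unbounded
component.
\item[(ii)] If $d=2$, then almost surely all components of
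$\R^2\setminus\C$ are bounded. The probability that the origin lies in one of
diameter at least $s$ is at most $Ce^{-cs}$, for absolute constants $c,C>0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:high}
There is $c>0$ such that $\alpha_p(d)\ge(1-2e^{-cd})\,2^{-d}$ for all large
$d$. Hence, by \eqref{eq:FPV},
\[
\lim_{d\to\infty}2^d\alpha_p(d)=1 .
\]
\end{theorem}

\begin{theorem}\label{thm:tail}
Let $\alpha=1$, and let $\omega_d$ be the volume of the unit ball. For all
$s>0$,
\[
\PP(X\ge s)\le\frac1{2\sqrt{\omega_d}}\Big(\frac2s\Big)^{d/2}.
\]
In particular, for $d=2$ and $p>0$, we have $\E X^p<\infty$ if and only if
$p<1$.
\end{theorem}

The proof of Theorem~\ref{thm:main} uses compactness and gives no numerical
value for $\alpha_0$. For $d\ge3$ we do not know whether the exponent in
Theorem~\ref{thm:tail} is optimal.

\subsection*{Outline}

At appetite $1-\eps$ the unclaimed set has density $\eps$, but the range of
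dependence grows as $\eps\to0$. We do not try to control this range. Instead
we show in Section~\ref{sec:conc} that the unclaimed volume in an arbitrary
bounded set $A$ has a Gaussian upper tail, with variance parameter the volume
of $A$, uniformly in $\eps$. This alone does not beat the entropy of lattice
paths. However, every path is nearly straight at some scale in a fixed finite
range. At that scale most of the path lies in a thin tube, chosen from a
family small enough for a union bound (Section~\ref{sec:paths}). So no long
path carries much unclaimed volume per unit length. Section~\ref{sec:geom}
shows that an unclaimed set of very small volume cannot obstruct connections
locally. Section~\ref{sec:main} combines these facts.
Theorem~\ref{thm:high} is proved separately, in Section~\ref{sec:high}.

\section{The allocation as a union of balls}\label{sec:balls}

\paragraph{Normalization.}
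From now on $|A|$ denotes the Lebesgue measure of $A$ divided by $\omega_d$.
Thus the open ball $B(x,t)$ has $|B(x,t)|=t^d$. After a dilation we may
assume that, with respect to $|\cdot|$, \emph{the appetite is $1$ and the
centers have intensity $\alpha$}. We write $\E_\alpha$ when the intensity
needs to be displayed.

The following description is a form of the Gale--Shapley construction and the
monotonicity properties of \cite{HHP1}. We give the short proofs. Let $\Xi$
be any locally finite set. For $r:\Xi\to[0,\infty]$ and $\xi\in\Xi$ put
\begin{align*}
W_\xi(r)&=\{x:\ \text{no }\zeta\in\Xi\text{ satisfies }
\|x-\zeta\|<\min(r_\zeta,\|x-\xi\|)\},\\
(\Phi r)_\xi&=\inf\{t\ge0:\ |W_\xi(r)\cap B(\xi,t)|\ge1\},
\qquad \inf\emptyset=\infty .
\end{align*}
Increasing the radii or adding centers shrinks $W_\xi(r)$, and so increases
$(\Phi r)_\xi$. Centers of radius $0$ have no effect on $W_\xi(r)$.

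If $r^n\uparrow r$, then $W_\xi(r^n)\downarrow W_\xi(r)$ and
$\Phi r^n\uparrow\Phi r$. Indeed, if $t=\lim_n(\Phi r^n)_\xi$ is finite, then
$|W_\xi(r^n)\cap B(\xi,t)|\ge1$ for all $n$, and this passes to the limit.
Therefore $r(\Xi):=\lim_n\Phi^n0$ is the least fixed point of $\Phi$. It is
measurable, translation equivariant and increasing in $\Xi$. Moreover,
\begin{equation}\label{eq:cont}
\Xi_n\uparrow\Xi\quad\Longrightarrow\quad r(\Xi_n)\uparrow r(\Xi),
\end{equation}
where $r(\Xi_n)$ is extended by zero. This is because the limit is a fixed
point that does not exceed $r(\Xi)$.

From now on $r=r(\Xi)$ and $W_\xi=W_\xi(r)$. Put
\[
T_\xi=W_\xi\cap B(\xi,r_\xi),\qquad U=\bigcup_{\xi\in\Xi}B(\xi,r_\xi),
\qquad V=\R^d\setminus U .
\]
A site $x$ lies in $T_\xi$ exactly when $\xi$ is nearest to $x$ among the
centers whose balls contain $x$. So the sets $T_\xi$ cover $U$, and they
overlap only on bisecting hyperplanes. The fixed point equation gives
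\begin{equation}\label{eq:basic}
r_\xi\ge1,\qquad |T_\xi|\le1,\qquad |T_\xi|=1\ \text{ if }r_\xi<\infty .
\end{equation}
Let $\psi=\Delta$ on the bisecting hyperplanes. Elsewhere let $\psi=\xi$ on
$T_\xi$ and $\psi=\infty$ on $V$. If $\xi$ covets $x$, then
$x\in B(\xi,r_\xi)$, so $x$ does not desire $\xi$. Thus $\psi$ is stable. For
Poisson centers it is therefore the stable allocation, and
$\C=\overline U$. (The choice of version does not affect $\C$. If
$\psi'(x)=\xi$ for a stable $\psi'$, then almost all of $B(\xi,\|x-\xi\|)$ is
claimed, so $x\in\overline U$.)

For $0<s<\infty$ define the set claimed within distance $s$, and the appetite
that remains at distance $s$, by
\begin{align*}
U_s&=\bigcup_\xi B(\xi,\min(r_\xi,s))=\bigcup_\xi\big(T_\xi\cap B(\xi,s)\big),\\
u_\xi(s)&=1-|T_\xi\cap B(\xi,s)|=\big(1-|W_\xi\cap B(\xi,s)|\big)^+ .
\end{align*}
We will work with the measure
\[
M_s(A)=|U_s\cap A|+\sum_{\xi\in\Xi\cap A}u_\xi(s).
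\]

\begin{lemma}\label{lem:M}
Let $A$ be a bounded Borel set.
\begin{enumerate}
\item[(a)] Adding one center to a finite set $\Xi$ increases $M_s(A)$ by an
amount in $[0,1]$.
\item[(b)] As $R\to\infty$, the value of $M_s(A)$ for $\Xi\cap B(0,R)$
increases to its value for $\Xi$.
\item[(c)] $\E_\alpha M_s(A)=\alpha|A|$ for every $\alpha>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Adding centers enlarges $U_s$ and shrinks each $W_\xi$, so it increases the
measure $M_s$. For finite $\Xi$ the total mass of $M_s$ is $\#\Xi$. This
proves (a). Part (b) follows from \eqref{eq:cont} and the resulting
convergence of the sets $W_\xi$. By stationarity (the mass transport
principle),
$\E|U_s\cap A|=\E\sum_{\xi\in\Xi\cap A}|T_\xi\cap B(\xi,s)|$. Hence
$\E M_s(A)=\E\,\#(\Xi\cap A)$, which is (c).
\end{proof}

\section{Concentration, and the proof of Theorem~\ref{thm:tail}}
\label{sec:conc}

The next elementary lemma bounds an exponential moment by a first moment at a
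different intensity. The volume of the region on which the function depends
does not appear in the bound.

\begin{lemma}\label{lem:conc}
Let $\Lambda$ be a ball. Let $F$ be a measurable real function of finite
subsets of $\Lambda$ such that $0\le F(\chi\cup\{x\})-F(\chi)\le1$ for all
$\chi$ and $x$. For real $\theta\ne0$ put $\tau=(e^\theta-1)/\theta>0$. Then
\[
\log\E_\alpha e^{\theta F(\Xi\cap\Lambda)}\le
\theta\,\E_{\tau\alpha}F(\Xi\cap\Lambda).
\]
\end{lemma}

\begin{proof}
Take $n$ large and let $Y_1,\dots,Y_n,Y_1',\dots,Y_n'$ be independent random
sets. Each $Y_j$ consists of one uniform point of $\Lambda$ with probability
$\alpha|\Lambda|/n$, and is empty otherwise. The $Y_j'$ are defined in the
same way with $\tau\alpha$ in place of $\alpha$. If $0\le f\le1$ and
$f(\emptyset)=0$, then $e^{\theta f}\le1+(e^\theta-1)f$ by convexity, and so
\begin{equation}\label{eq:onestep}
\E e^{\theta f(Y_j)}\le\exp\big((e^\theta-1)\E f(Y_j)\big)
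=\exp\big(\theta\,\E f(Y_j')\big).
\end{equation}
Let $\chi_j=Y_1\cup\dots\cup Y_j$ and
$F_j(\chi)=\E F(\chi\cup Y'_{j+1}\cup\dots\cup Y_n')$. Condition on
$\chi_{j-1}$ and apply \eqref{eq:onestep} to
$f(Y)=F_j(\chi_{j-1}\cup Y)-F_j(\chi_{j-1})$. This gives
$\E e^{\theta F_j(\chi_j)}\le\E e^{\theta F_{j-1}(\chi_{j-1})}$. Iterating,
\[
\E e^{\theta F(Y_1\cup\dots\cup Y_n)}\le
\exp\big(\theta\,\E F(Y_1'\cup\dots\cup Y_n')\big).
\]
Decompose both expectations according to the number $k$ of points, and let
$n\to\infty$. The binomial weights converge to Poisson weights. Dominated
convergence applies, since $0\le F(\chi)-F(\emptyset)\le\#\chi$ and
$\binom nk(a/n)^k\le a^k/k!$.
\end{proof}

\begin{proposition}\label{prop:conc}
Let $A$ be a bounded Borel set. For all $\alpha,s>0$ and $\theta\in\R$,
\begin{equation}\label{eq:subP}
\log\E_\alpha e^{\theta M_s(A)}\le\alpha|A|(e^\theta-1).
\end{equation}
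If $\alpha\le1$ and $\theta\ge0$, then
\begin{equation}\label{eq:vac}
\log\E_\alpha e^{\theta|V\cap A|}\le|A|\big((1-\alpha)\theta+\theta^2/2\big).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:M}(a), Lemma~\ref{lem:conc} applies to the value of
$M_s(A)$ computed from the centers in $\Lambda=B(0,R)$. Let $R\to\infty$. By
Lemma~\ref{lem:M}(b) and (c),
\[
\log\E_\alpha e^{\theta M_s(A)}\le\theta\,\E_{\tau\alpha}M_s(A)
=\theta\tau\alpha|A| ,
\]
which is \eqref{eq:subP}. If $\alpha\le1$, all centers are sated, so almost
surely $M_s(A)\to|U\cap A|=|A|-|V\cap A|$ as $s\to\infty$. Apply
\eqref{eq:subP} with $-\theta$ and use bounded convergence. The left side of
\eqref{eq:vac} is then at most $|A|(\theta+\alpha(e^{-\theta}-1))$. Finally,
$e^{-\theta}-1\le-\theta+\theta^2/2$.
\end{proof}

To prove Theorem~\ref{thm:tail} we combine this with a consequence of
stability that also underlies the bound of \cite{HPPS}: centers and sites
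that are not served within distance $s$ cannot be close to each other.

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Let $\alpha=1$, $A=B(0,s/2)$, $v=|A|$ and $M=M_s(A)$. Then $\E M=v$.
Expanding \eqref{eq:subP} to second order at $\theta=0$ gives
$\operatorname{Var}M\le v$.

If $u_\xi(s)>0$ for some $\xi\in\Xi\cap A$, then $r_\xi\ge s$, so
$A\subset U_s$ and $M\ge v$. Otherwise $M=|U_s\cap A|$. In both cases
$|A\setminus U_s|=(v-M)^+$. By stationarity,
\[
\PP(X\ge s)=\PP(0\notin U_s)=\frac{\E(v-M)^+}{v}=\frac{\E|M-v|}{2v}
\le\frac1{2\sqrt v}.
\]
Here $v$ is the expected number of centers in a ball of diameter $s$. In the
units of the introduction this number is $\omega_d(s/2)^d$. The last
assertion of the theorem follows because $\E X=\infty$ for $d=2$
\cite{HHP1}.
\end{proof}

\section{Paths through a sparse random set}\label{sec:paths}

A \emph{$*$-path of length $n$} is a sequence $\gamma(0),\dots,\gamma(n)$ of
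distinct points of $\Z^2$ with $\|\gamma(i+1)-\gamma(i)\|_\infty=1$. We say
that it is \emph{half in} a set $\HH$ if $\gamma(i)\in\HH$ for at least $n/2$
indices $0\le i<n$.

The principle that a curve of finite length is nearly straight at most scales
is familiar from the work of Jones \cite{Jon}. In percolation it appears in
the work of Aizenman and Burchard \cite{AB}. We need only a simple martingale
version.

\begin{proposition}\label{prop:paths}
For every $D\ge1$ there are $\eps_0>0$ and a positive integer $N$ with the
following property. Let $\HH\subset\Z^2$ be a random set such that
\begin{equation}\label{eq:hyp}
\log\E e^{\theta\,\#(\HH\cap S)}\le D\,(\eps_0\theta+\theta^2)\,\#S
\qquad\text{for all finite }S\subset\Z^2\text{ and all }\theta\ge0 .
\end{equation}
Then, for every positive multiple $n$ of $N$,
\[
\PP(\text{some $*$-path of length $n$ from $0$ is half in }\HH)\le Ne^{-n/N}.
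\]
\end{proposition}

\begin{proof}
Put $\beta=1/(2400D)$. Choose an integer $m\ge1$ with
$\beta m/8\ge2\log(2m+3)+1$, and set
\[
J=(16m)^2,\qquad N=2^{2J},\qquad\eps_0=\beta m/N .
\]

\emph{Step 1: each path is nearly straight at some scale.}
Let $\gamma$ be a $*$-path of length $n$ from $0$. For $0\le k\le2J$, let
$\gamma_k$ agree with $\gamma$ at multiples of $2^k$ and be linear in
between. For $0\le i<n$ put $g_k(i)=\gamma_k(i+1)-\gamma_k(i)$. Then $g_k$ is
obtained by averaging $g_0$ over dyadic blocks of length $2^k$. So the
differences $g_{j-1}-g_j$ are the projections of $g_0$ onto mutually
orthogonal subspaces of $\ell^2$. Put
$a_j=\sum_{i<n}\|g_{j-1}(i)-g_j(i)\|$. By the Cauchy--Schwarz inequality,
\[
\sum_{j=1}^{2J}a_j^2\le n\sum_{i<n}\|g_0(i)\|^2\le2n^2 .
\]
Since $\gamma_{j-1}-\gamma_j$ vanishes at multiples of $2^j$, we have
$\sum_{i<n}\|\gamma_{j-1}(i)-\gamma_j(i)\|\le2^ja_j$. Consequently
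\[
\sum_{k=1}^{2J}2^{-k}\sum_{i<n}\|\gamma(i)-\gamma_k(i)\|
\le\sum_{k=1}^{2J}\sum_{j=1}^k2^{j-k}a_j\le2\sum_{j=1}^{2J}a_j\le4n\sqrt J .
\]
Hence some $k\in\{J+1,\dots,2J\}$ satisfies
\[
2^{-k}\sum_{i<n}\|\gamma(i)-\gamma_k(i)\|\le\frac{4n}{\sqrt J}=\frac n{4m}.
\]
Write $t=2^k$ and $w=t/m\ge1$. Then $\|\gamma(i)-\gamma_k(i)\|\le w$ for all
but at most $n/4$ indices $i<n$.

\emph{Step 2: a small family of tubes.}
Consider sequences $y_0=0,y_1,\dots,y_{n/t}$ in $w\Z^2$ with
$\|y_{j+1}-y_j\|_\infty\le(m+1)w$. For each such sequence, form the set $S$ of
points of $\Z^2$ within $\ell^\infty$-distance $2w$ of the polygonal line
through the $y_j$. Let $\mathcal S_k$ be the family of these sets. Then
\[
\#\mathcal S_k\le(2m+3)^{2n/t},\qquad
\#S\le\frac nt(m+2)(6w+1)^2\le\frac{150\,nt}m\quad(S\in\mathcal S_k).
\]
For the second bound, place $m+2$ equally spaced points on each edge of the
line. Every point of $S$ is within $\ell^\infty$-distance $3w$ of one of
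them.

Suppose that $\gamma$ is half in $\HH$. Take $k$ from Step 1, and let $y_j$ be
a point of $w\Z^2$ nearest to $\gamma(jt)$. The resulting set
$S\in\mathcal S_k$ contains all but at most $n/4$ of the points $\gamma(i)$,
$i<n$. These points are distinct, so $\#(\HH\cap S)\ge n/4$.

\emph{Step 3: the union bound.}
Fix $k$ and $S\in\mathcal S_k$, and take $\theta=\beta m/t\ge\eps_0$. By
\eqref{eq:hyp} and Markov's inequality,
\[
\PP\big(\#(\HH\cap S)\ge n/4\big)
\le\exp\Big(-\frac{\theta n}4+300D\theta^2\frac{nt}m\Big)
=\exp\Big(-\frac{\beta m}8\cdot\frac nt\Big).
\]
By the choice of $m$, the sum over $S\in\mathcal S_k$ is at most
$e^{-n/t}\le e^{-n/N}$. There are $J\le N$ values of $k$.
\end{proof}

\section{Small unclaimed volume forces a large component}\label{sec:geom}

A set of small volume can in general disconnect space. We show that the
unclaimed set can do so only by following the boundary of a convex set, and
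that a mild condition on the centers prevents this.

Let $b\ge1$ be an integer, and put
\[
\ell=52b^2,\qquad Q=B(0,2\ell),\qquad Q'=B(0,\ell).
\]
Call a locally finite set $\Xi$ \emph{regular} if every closed line segment
of length $b$ contained in $Q$ has a point within distance $1/2$ of $\Xi$.

\begin{lemma}\label{lem:geom}
There is $\kappa=\kappa(d,b)\in(0,1]$ such that, if $\Xi$ is regular and
$|V\cap Q|\le\kappa$, then some component $K$ of $U\cap Q$ satisfies
$|Q'\setminus K|<2^{-d-1}|Q'|$.
\end{lemma}

\begin{proof}
Suppose not. Then there are regular sets $\Xi_n$, with associated sets $U_n$
and $V_n$, such that $|V_n\cap Q|\to0$ and the conclusion fails for each $n$.
The compact sets $V_n\cap\overline Q$ are nonempty. Passing to a subsequence,
they converge in the Hausdorff metric to a compact set $Z$. By
\eqref{eq:basic}, a point within distance $1/2$ of $\Xi_n$ is at distance at
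least $1/2$ from $V_n$. Therefore
\begin{equation}\label{eq:R}
\text{every segment of length $b$ in $Q$ has a point at distance at least
$1/2$ from $Z$.}
\end{equation}
We will find a connected open set $G\subset Q\setminus Z$ with
\begin{equation}\label{eq:goal}
|Q'\setminus G|\le4^{-d}|Q'| .
\end{equation}
This gives a contradiction. Indeed, $G$ is an increasing union of compact
connected sets, each of these lies in $U_n\cap Q$ for large $n$, and
$4^{-d}<2^{-d-1}$.

Let $P$ be the convex hull of $Z$, and let $P^\circ\subset Q$ be its
interior.

\emph{Step 1: $Z\cap P^\circ$ is locally finite in $P^\circ$.}
Let $x\in Z\cap P^\circ$, and choose $\delta>0$ with
$\overline B(x,4\delta)\subset P$. For all large $n$ the following holds: for
every unit vector $e$ there is $y\in V_n\cap\overline Q$ with
$e\cdot(y-x)\ge3\delta$.

Call $\xi\in\Xi_n$ \emph{relevant} if $B(\xi,r_\xi)$ meets $B(x,\delta)$.
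Suppose that $\xi$ is relevant and $L=\|\xi-x\|\ge\delta$. Take
$e=(\xi-x)/L$ and the corresponding $y$. Since $y\notin B(\xi,r_\xi)$,
\[
(L-\delta)^2\le r_\xi^2\le\|y-\xi\|^2\le16\ell^2-6L\delta+L^2 ,
\]
and so $L\le4\ell^2/\delta$. Fix any $y_n\in V_n\cap\overline Q$. All
relevant centers lie within distance $R=4\ell^2/\delta+\delta+4\ell$ of
$y_n$, so their radii are at most $R$. By \eqref{eq:basic} they are sated,
and their territories lie in $B(y_n,2R)$. Hence there are at most $(2R)^d$
relevant centers.

Along a further subsequence, the number of relevant centers is constant, and
their positions and radii converge. Let $B_1,\dots,B_k$ be the limiting open
balls. The set $Z$ is disjoint from each $B_j$. The closed balls
$\overline B_j$ cover $B(x,\delta)$, since otherwise a fixed small ball would
lie in $V_n\cap Q$ for all large $n$ in the subsequence.

Suppose that two distinct points $y,y'\in Z\cap B(x,\delta)$ belong to
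exactly the same closed balls $\overline B_j$. They lie on the boundary of
each such ball, so the line through them meets that ball exactly in the
segment $[y,y']$. For small $t>0$, the point $y+t(y-y')$ then lies in
$B(x,\delta)$ but in none of $\overline B_1,\dots,\overline B_k$. This is
impossible. Thus $\#(Z\cap B(x,\delta))\le2^k$.

\emph{Step 2: the degenerate cases.}
If $P\cap Q'=\emptyset$, take $G=Q'$. So assume that $P$ meets $Q'$. If
$P^\circ=\emptyset$, then $P$ lies in a hyperplane $H$ that meets $Q'$. The
set $H\cap Q$ contains a segment of length $b$, so by \eqref{eq:R} it
contains a point outside $Z$. Let $G$ be the union of $Q\setminus H$ and a
small ball around this point. Then \eqref{eq:goal} holds.

\emph{Step 3: the case where $P$ meets $Q'$ and $P^\circ\ne\emptyset$.}
Since $d\ge2$, Step 1 shows that $P^\circ\setminus Z$ is connected and has
full measure in $P$. Let $G_0$ be the component of $Q\setminus Z$ that
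contains it. If $Q'\setminus P\subset G_0$, take $G=G_0$.

Otherwise some component $O$ of $Q\setminus P$ meets $Q'$ and is disjoint
from $G_0$. Let $\Sigma=\partial O\cap Q$, a subset of $\partial P$. It has
three properties.
\begin{itemize}
\item There is a point $z\in\Sigma\cap Q'$, because $Q'$ is connected and
meets both $O$ and $P$.
\item $\Sigma\subset Z$, because a small ball around a point of
$\Sigma\setminus Z$ would join $O$ to $P^\circ\setminus Z$.
\item $\Sigma$ is relatively closed and open in $\partial P\cap Q$. For
openness, recall that the boundary of a convex body is locally the graph of a
continuous function. So each boundary point has arbitrarily small
neighbourhoods whose intersection with $\R^d\setminus P$ is connected.
\end{itemize}

We claim that $P\subset\overline B(z,\ell/4)$. If not, choose
$y\in P^\circ$ with $\|y-z\|>\ell/4$, and a two-dimensional plane through $y$
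and $z$. This plane meets $\partial P$ in a closed convex curve through $z$,
of length greater than $\ell/4=13b^2$. An arc of this curve of length $13b^2$
starting at $z$ stays in $Q$. It therefore lies in $\Sigma$, and hence in
$Z$.

Cut this arc into $13b$ arcs of length $b$. The total turning of a closed
convex curve is $2\pi$, so along one of these arcs the tangent turns by at
most $2\pi/(13b)$. Parametrize that arc by length as $\varphi:[0,b]\to Z$,
and let $e$ be its initial unit tangent. Then
\[
\|\varphi(t)-\varphi(0)-te\|\le2\pi/13<1/2\qquad(0\le t\le b).
\]
The segment $\{\varphi(0)+te:0\le t\le b\}$ lies in $Q$. This contradicts
\eqref{eq:R} and proves the claim.

Now $G=Q\setminus\overline B(z,\ell/4)$ is open and connected, avoids $Z$,
and satisfies \eqref{eq:goal}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Let $1/2\le\alpha\le1$. In this range the dilation made in
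Section~\ref{sec:balls} changes lengths by a factor bounded above and below.
For $z\in\Z^2$ put
\[
x_z=(\ell z,0)\in\R^2\times\R^{d-2},\qquad Q_z=x_z+Q,\qquad Q_z'=x_z+Q'.
\]

\paragraph{Irregular points.}
Call $z$ \emph{irregular} if $\Xi-x_z$ is not regular. This event depends
only on $\Xi\cap B(x_z,3\ell)$. Fix a $1/4$-net of $Q$ with at most
$C_d\ell^d$ points. If $\Xi$ is not regular, then two points of the net span
a segment of length at least $b-1/2$ whose $1/4$-neighbourhood contains no
center. Hence
\[
\PP(z\text{ is irregular})\le q(b):=C_d^2\ell^{2d}e^{-c_db},
\]
with $c_d>0$, and $q(b)\to0$ as $b\to\infty$. Fix $b$ such that
$16\,q(b)^{1/72}\le e^{-1}$.

Irregularity is independent for distinct points in one coset of $6\Z^2$, and
among any $n/2$ points at least $n/72$ lie in one coset. There are at most
$8^n$ $*$-paths of length $n$ from $0$, and $2^n$ sets of indices $i<n$. So
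the probability that some $*$-path of length $n$ from $0$ is half in the set
of irregular points is at most $16^nq(b)^{n/72}\le e^{-n}$.

\paragraph{Heavy points.}
Take $\kappa$ from Lemma~\ref{lem:geom}. Call $z$ \emph{heavy} if
$|V\cap Q_z|>\kappa$, and let $\HH$ be the set of heavy points. For a finite
set $S\subset\Z^2$ let $A=\bigcup_{z\in S}Q_z$. Each site lies in at most
$16$ of the balls $Q_z$, so
\[
\#(\HH\cap S)\le\frac{16}\kappa|V\cap A|,\qquad|A|\le(2\ell)^d\,\#S .
\]
Put $D=(2\ell)^d(16/\kappa)^2$, which depends only on $d$. By
\eqref{eq:vac},
\[
\log\E e^{\theta\,\#(\HH\cap S)}\le D\big((1-\alpha)\theta+\theta^2\big)\#S
\qquad(\theta\ge0).
\]
Take $\eps_0$ and $N$ from Proposition~\ref{prop:paths}, and set
$\alpha_0=\max(1/2,1-\eps_0)$. The proposition applies to $\HH$ for all
$\alpha\in[\alpha_0,1]$. Fix such an $\alpha$.

\paragraph{Good points.}
Call $z$ \emph{bad} if it is irregular or heavy, and \emph{good} otherwise. A
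$*$-path of bad points is half in $\HH$ or half in the set of irregular
points. Shortening a path so that its length is a multiple of $N$, and using
stationarity, we obtain
\begin{equation}\label{eq:bad}
\PP(\text{there is a $*$-path of bad points of length $n$ from }z)\le Ce^{-cn}
\end{equation}
for all $n$ and $z$, where $c,C>0$ depend only on $d$.

We use planar duality for site percolation. A lattice rectangle has either a
nearest-neighbour crossing by good points in the long direction, or a
$*$-crossing by bad points in the short direction. By \eqref{eq:bad}, a
rectangle with short side $n$ and long side at most $4n$ therefore has a good
crossing in the long direction with probability at least
$1-C(4n+1)e^{-cn}$.

For good $z$, Lemma~\ref{lem:geom} gives a connected open set
$K_z\subset U\cap Q_z$ with $|Q_z'\setminus K_z|<2^{-d-1}\ell^d$. If $z$ and
$z'$ are nearest neighbours, then $Q_z'\cap Q'_{z'}$ contains a ball of
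radius $\ell/2$, whose volume is $2^{-d}\ell^d$. Hence
\begin{equation}\label{eq:glue}
K_z\cap K_{z'}\ne\emptyset\qquad\text{whenever $z,z'$ are good nearest
neighbours.}
\end{equation}

\paragraph{Proof of (i).}
Consider the rectangles $[0,2^{j+1}]\times[0,2^j]$ for even $j$, and
$[0,2^j]\times[0,2^{j+1}]$ for odd $j$. By the Borel--Cantelli lemma, almost
surely all but finitely many of them have good crossings in the long
direction. Consecutive crossings intersect, so there is an infinite
nearest-neighbour connected set of good points. By \eqref{eq:glue}, the union
of the corresponding sets $K_z$ is an unbounded connected open subset of
$U\cap(\R^2\times[-2\ell,2\ell]^{d-2})$. This proves (i).

In particular, almost surely some rational point lies in an unbounded
component of $\C$. By stationarity the origin does so with positive
probability. Thus $\alpha_p(d)\le\alpha_0<1$.

\paragraph{Proof of (ii).}
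Let $d=2$ and $n>3$. Using four rectangles, with probability at least
$1-4C(4n+1)e^{-cn}$ there is a nearest-neighbour circuit of good points $z_i$
around the origin in $[-2n,2n]^2\setminus(-n,n)^2$. Choose a point in each
$K_{z_i}\cap K_{z_{i+1}}$, and join successive chosen points by curves inside
the sets $K_{z_i}$. This gives a loop in $U$. Suitably parametrized, it stays
within distance $3\ell$ of the polygon through the points $x_{z_i}$. So it
has nonzero winding number around every point of $B(0,(n-3)\ell)$.

Every component of $V$ that meets this ball is therefore contained in
$[-(2n+3)\ell,(2n+3)\ell]^2$. Since $\R^2\setminus\C\subset V$, the
exponential bound follows. The Borel--Cantelli lemma shows that all
components are bounded. \qed

\section{Proof of Theorem~\ref{thm:high}}\label{sec:high}

Throughout this section $d$ is large. Set
\[
\delta=\frac1{100},\qquad\eta=e^{-\delta^2d/20},\qquad
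\alpha=(1-2\eta)2^{-d},\qquad\rho=(1+\eta)^{1/d}.
\]
Then $\alpha(2\rho)^d\le1-\eta$. We show that the component of the origin in
$\C$ is almost surely bounded. This proves the theorem with $c=\delta^2/20$.

Since $\alpha<1$, there are unclaimed sites, so all radii are finite almost
surely. Say that a center $\xi$ has \emph{type} $0$ if $r_\xi\le\rho$.
Otherwise its type is the least $k\ge1$ with $r_\xi\le2^k$.

\paragraph{Step 1: a large radius has a local witness.}
For $x\in\R^d$ define the following events. In each of them, a center at $x$
itself is not counted.
\begin{itemize}
\item $E_1(x)$: there is a center in $B(x,\delta)$, or there are at least
$d^2$ centers in $B(x,2\rho)$.
\item $E_k(x)$, for $k\ge2$: there are at least $2^{(k-1)d}-1$ centers in
$B(x,2^k)$.
\end{itemize}
The event $E_k(x)$ depends only on the centers in $B(x,2^{k+1})$. We claim
that if $\xi$ has type $k\ge1$, then $E_k(\xi)$ occurs.

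For $k\ge2$ this is the counting argument of
\cite[Proposition 11(ii)]{HHP2}, which is also used in \cite{FPV,Gou}. With
$t=2^{k-1}<r_\xi$ we have $B(\xi,t)\subset U_t$. So $B(\xi,t)$ is covered by
territories of centers in $B(\xi,2t)$, and there must be at least $t^d$ such
centers, including $\xi$.

For $k=1$, suppose that $E_1(\xi)$ fails. Let $\zeta\ne\xi$ be a center, and
let $e$ be the unit vector from $\xi$ towards $\zeta$. A point
$y\in B(\xi,\rho)$ can be strictly closer to $\zeta$ than to $\xi$ only if
$\zeta\in B(\xi,2\rho)$ and $(y-\xi)\cdot e>\delta/2$. In that case
\[
\|y-\xi-\tfrac\delta2e\|^2\le\rho^2-\delta^2/4\le1-\delta^2/8 .
\]
For each $\zeta$, such points $y$ thus fill a volume of at most
$e^{-\delta^2d/16}$. Since $W_\xi$ contains the Voronoi cell of $\xi$,
\[
|W_\xi\cap B(\xi,\rho)|\ge1+\eta-d^2e^{-\delta^2d/16}\ge1 .
\]
Hence $r_\xi\le\rho$, which proves the claim.

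\paragraph{Step 2: witnesses are rare.}
Put $p_0=1$ and $R_0=\rho$. For $k\ge1$ put $p_k=\PP(E_k(x))$ and
$R_k=5\cdot2^k$. A Poisson variable $Y$ of mean $\mu$ satisfies
$\PP(Y\ge j)\le\mu^j/j!$ for integers $j\ge0$, and
$\PP(Y\ge u)\le\exp(-(u-\mu)^2/(2u))$ for $u\ge\mu$. The mean number of
centers is at most $1$ in $B(x,2\rho)$, and equals $(1-2\eta)2^{(k-1)d}$ in
$B(x,2^k)$. Therefore
\[
p_1\le2^{-d}\delta^d+\frac1{(d^2)!},\qquad
p_k\le\exp\big(-\tfrac12\eta^2\,2^{(k-1)d}\big)\quad(k\ge2).
\]
Since $R_1^{2d}=\delta^{-d}$ and $\eta^2\ge2^{-d/2}$, we obtain for large $d$
\begin{equation}\label{eq:sigma}
\sum_{k\ge1}p_kR_k^{2d}\le2^{-d}+\frac{100^d}{(d^2)!}
+\sum_{k\ge2}(5\cdot2^k)^{2d}\exp\big(-\tfrac12\,2^{(k-3/2)d}\big)\le\eta .
\end{equation}

For each $L$, the expected number of centers whose closed balls
$\overline B(\xi,r_\xi)$ meet $B(0,L)$ is at most
$\alpha\sum_{k\ge0}p_k(L+R_k)^d<\infty$. So these closed balls almost surely
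form a locally finite family, and their union is $\C$.

\paragraph{Step 3: chains with disjoint witnesses.}
Consider a sequence $(x_1,k_1),\dots,(x_n,k_n)$, where the $x_i$ are distinct
centers and the $k_i\ge0$ are integers. Call it \emph{admissible} if
\begin{enumerate}
\item[(a)] $\|x_1\|\le R_{k_1}$, and
$\|x_{i+1}-x_i\|\le R_{k_i}+R_{k_{i+1}}$ for $i<n$;
\item[(b)] $E_{k_i}(x_i)$ occurs whenever $k_i\ge1$;
\item[(c)] the balls $B(x_i,2^{k_i+1})$ with $k_i\ge1$ are pairwise disjoint,
and each contains no $x_j$ with $j\ne i$.
\end{enumerate}
Suppose that the component of the origin in $\C$ is unbounded. We show that
there are then infinitely many admissible sequences.

Let $y$ be a point of this component. By local finiteness, there is a finite
set $\Gamma$ of centers such that
$\bigcup_{\xi\in\Gamma}\overline B(\xi,r_\xi)$ is connected and contains $0$
and $y$. Go through the centers of positive type in $\Gamma$ in order of
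decreasing type. Select a center $\xi$ of type $k$ if its \emph{witness ball}
$B(\xi,2^{k+1})$ is disjoint from the witness balls selected earlier. Then
select all centers of type $0$ in $\Gamma$ that lie outside the selected
witness balls.

Each unselected $\zeta\in\Gamma$ lies within distance $2^{k+2}$ of a selected
center $\xi$ whose type $k\ge1$ is at least the type of $\zeta$. Hence
$\overline B(\zeta,r_\zeta)\subset\overline B(\xi,R_k)$. So the balls
$\overline B(\xi,R_k)$, with $\xi$ selected and $k$ its type, cover a
connected set containing $0$ and $y$. A shortest chain of these balls from
$0$ to $y$ gives an admissible sequence with
$y\in\overline B(x_n,R_{k_n})$. Since $\|y\|$ can be arbitrarily large, there
are infinitely many admissible sequences.

\paragraph{Step 4: counting.}
Fix $n$ and $k_1,\dots,k_n$. By the multivariate Mecke formula
\cite[Theorem 4.4]{LP}, the expected number of admissible sequences with these
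labels is $\alpha^n$ times the integral, over $(x_1,\dots,x_n)$, of the
probability that the sequence is admissible for $\Xi\cup\{x_1,\dots,x_n\}$.
When (c) holds, the events in (b) are independent and are not affected by the
added points. The expected number is therefore at most
\[
\alpha^nR_{k_1}^d\prod_{i=1}^np_{k_i}\prod_{i=1}^{n-1}(R_{k_i}+R_{k_{i+1}})^d
\le\prod_{i=1}^n\Big[\alpha(2\rho)^d\,p_{k_i}\,(R_{k_i}/\rho)^{2d}\Big].
\]
Here we used $R+R'\le2\rho\,(R/\rho)(R'/\rho)$ for $R,R'\ge\rho$. Sum over
the labels and use \eqref{eq:sigma}. The expected number of admissible
sequences of length $n$ is at most
\[
\big[(1-\eta)(1+\eta)\big]^n=(1-\eta^2)^n .
\]
This is summable in $n$, so almost surely there are only finitely many
admissible sequences. By Step 3, the component of the origin is almost surely
bounded. \qed

\end{document}
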